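\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbf{C}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ud}{{\underline{\mathbf{d}}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
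\numberwithin{equation}{section}

\begin{document}

\title[Lusztig sheaves in arbitrary characteristic]{Microlocal characterization of Lusztig sheaves in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary quiver, we show that an equivariant constructible complex on a representation space has strongly semi-nilpotent singular support if and only if it can be built from Lusztig's complexes by shifts and cones. Both the ground field and the coefficient field may have positive characteristic, and no tameness is assumed. In particular, Lusztig's microlocal conjecture holds in every characteristic and has a modular version. For the Fourier dual nilpotent variety, the same statement holds for monodromic complexes; in characteristic $p$ this restriction is necessary exactly when there is a loop. We deduce that the category of such complexes does not depend on the ground field, and we count its simple objects.
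\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main results}
We consider varieties over a field $k$ and sheaves with coefficients in a field $\kk$, in one of two settings.
\begin{itemize}
\item[(C)] $k=\C$ with the classical topology, and $\kk$ is any algebraically closed field.
\item[(P)] $k$ is algebraically closed of characteristic $p>0$, the topology is \'etale, and $\kk=\overline{\mathbf Q}_\ell$ or $\overline{\mathbf F}_\ell$ with $\ell\neq p$.
\end{itemize}
In setting (P), the singular support $SS$ is that of Beilinson \cite{Be} and Barrett \cite{Ba}.

Let $Q=(I,\Omega)$ be a finite quiver, loops and cycles being allowed, and let $\dd\in\mathbf N^I$. The group $G_\dd=\prod_i\GL_{d_i}$ acts on the representation space $E_\dd$. A point $(x,\xi)$ of $T^*E_\dd$ is a representation of the doubled quiver $\overline Q$, and the moment map is $\mu(x,\xi)=\sum_{\alpha\in\Omega}[x_\alpha,\xi_\alpha]$.

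A flag $U_\bullet$ of graded subspaces of $k^\dd$ is \emph{discrete} if each subquotient is concentrated at one vertex. For a discrete flag-type $\ud$, the \emph{Lusztig complex} $L_\ud$ is the direct image of the constant sheaf under the proper map
\[
\pi_\ud:\{(x,U_\bullet)\mid U_\bullet\text{ has type }\ud,\ xU_t\subset U_{t-1}\text{ for all }t\}\longrightarrow E_\dd .
\]
The corresponding nilpotent variety \cite{Lu2,Bo,BSV} is
\[
\Lambda_\dd=\{(x,\xi)\in\mu^{-1}(0)\mid xU_t\subset U_{t-1}\text{ and }\xi U_t\subset U_t\text{ for some discrete flag }U_\bullet\}.
\]
This is the strongly semi-nilpotent variety $\Lambda^{\mathrm{nil},1}_\dd$ of \cite{H1}. For loop-free $Q$ it is Lusztig's nilpotent variety.

Lusztig \cite[\S10.3]{Lu1} conjectured, for loop-free quivers and in characteristic zero, that every simple equivariant perverse sheaf with singular support in $\Lambda_\dd$ is a shifted direct summand of some $L_\ud$. Hennecart \cite{H1} proved this for finite type and affine quivers, extended the conjecture to quivers with loops, and settled the $g$-loop quivers. Our main result removes the restrictions on the quiver and on both characteristics, and it describes the whole derived category.

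\begin{theorem}\label{main}
Let $Q$ be any quiver, and work in setting \textup{(C)} or \textup{(P)}. A complex $K\in D^b_{G_\dd}(E_\dd,\kk)$ satisfies $SS(K)\subset\Lambda_\dd$ if and only if it lies in the triangulated subcategory generated by the complexes $L_\ud$.

In particular, a simple equivariant perverse sheaf has singular support in $\Lambda_\dd$ if and only if it is a composition factor of some $\pH^j(L_\ud)$. If $\kk$ has characteristic zero, this means that it is a shifted direct summand of some $L_\ud$.
\end{theorem}

Only shifts and cones are used in the generation, not direct summands. Equivariance is needed: for $Q=A_2$ and $\dd=(1,1)$, all Kummer sheaves have singular support in $\Lambda_\dd$.

Exchanging the roles of $x$ and $\xi$ gives a second variety $\Lambda^1_\dd$. Replacing the condition $xU_t\subset U_{t-1}$ by $xU_t\subset U_t$ gives complexes $L^1_\ud$. For this pair the answer depends on the characteristic of $k$. A complex is \emph{monodromic} if its cohomology sheaves are local systems, tame in setting (P), on the orbits of the dilation action.

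\begin{theorem}\label{dual}
A complex $K\in D^b_{G_\dd}(E_\dd,\kk)$ lies in the triangulated subcategory generated by the $L^1_\ud$ if and only if it is monodromic and $SS(K)\subset\Lambda^1_\dd$. In setting \textup{(C)} the monodromicity condition is redundant. In setting \textup{(P)} it is redundant if and only if no vertex in the support of $\dd$ carries a loop.
\end{theorem}

Let $\DD_\dd\subset D^b_{G_\dd}(E_\dd,\kk)$ be the full subcategory defined by $SS(K)\subset\Lambda_\dd$.

\begin{cor}\label{count}
\begin{enumerate}
\item In setting \textup{(P)}, there is a perverse t-exact equivalence between $\DD_\dd$ and the corresponding category over $\C$ with the same coefficients. It preserves the complexes $L_\ud$.
\item In both settings, the number of simple perverse sheaves in $\DD_\dd$ is the number of irreducible components of the complex variety $\Lambda_\dd$. In setting \textup{(C)}, their characteristic cycles form a basis of the free abelian group on these components.
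\end{enumerate}
\end{cor}

For $k=\kk=\C$, the two theorems prove the conjecture of \cite[\S10]{H1} for discrete flags and all quivers. That conjecture also has two variants using non-discrete flags. They agree with ours when all oriented cycles of $Q$ are made of loops, and we do not treat them otherwise.

\subsection{Earlier work and the analogy with character sheaves}
The model for these statements is the theorem of Mirkovi\'c and Vilonen on character sheaves \cite{MV}. For loop-free quivers, Webster \cite{We} deduced Lusztig's conjecture from an unpublished theorem of Baranovsky and Ginzburg; see \cite[\S1.6]{H1}. The preprint \cite{FLX} of Fang, Lan and Xiao announces a proof of Lusztig's original conjecture for all loop-free quivers. We use neither of these works. We know of no earlier result with $k$ or $\kk$ of positive characteristic, apart from cases that reduce to finitely many orbits.

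Each characteristic brings a difficulty. If $\operatorname{char}\kk>0$, the decomposition theorem fails. If $\operatorname{char}k>0$, there are no $D$-modules at our disposal, singular supports need not be Lagrangian, and affine spaces carry many local systems. Theorem \ref{dual} shows that the last phenomenon does change the answer.

\subsection{Steps of the proof}
We write $\Hom(F,B)$ as the cohomology of a complex of vanishing cycles on the representation space of a tripled quiver. This complex is a substitute for the functor $\mu hom$ of \cite{KS}, and the formula is a form of dimensional reduction \cite{Da}. Modulo induced complexes, its ordinary and compactly supported direct images can both be computed on a noncommutative Hilbert scheme, where they agree. Artin vanishing then gives a numerical constraint on any simple object that does not occur in an induction. The idea of exploiting such a cohomological shift comes from the treatment of the long wall-crossing functor by Bezrukavnikov and Losev \cite{BL}.

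The constraint forces some vertex to have few neighbours, and such vertices are treated directly. A second use of the vanishing cycle complex passes from composition factors to generation. This step is modelled on Lusztig's argument at a sink \cite{Lu2} and on the Morse decomposition of McGerty and Nevins \cite{MN}. For quivers with one vertex we adapt Hennecart's purity argument \cite{H1}.

\subsection{Contents of the paper}
Section \ref{sec:ind} concerns induction and restriction, and Section \ref{sec:nil} the nilpotent variety. Section \ref{sec:one} treats quivers with one vertex. The two main propositions are in Section \ref{sec:van}. Theorem \ref{main} is proved in Section \ref{sec:proof} and its consequences in Section \ref{sec:cons}. The appendix states the general facts (S1)--(S4), (V), (H1), (H2), (F1) and (F2) that we quote.

\subsection{Notations}
We write $E=E_\dd$ and $G=G_\dd$ when $\dd$ is fixed. The basis of $\mathbf Z^I$ is $(\one_i)$, the Euler form is $\langle-,-\rangle$, and $g_i$ is the number of loops at $i$. Thus $\dim E-\dim G=-\langle\dd,\dd\rangle$. Functors are derived, Tate twists are ignored, and $\mathbb D$ is Verdier duality. Perverse degrees are those of the underlying variety. A \emph{constituent} of $K$ is a composition factor of some $\pH^j(K)$. A \emph{simple} object is a simple perverse sheaf.

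\section{Induction and restriction functors}\label{sec:ind}

\subsection{Definitions}
Let $0\leq\ee\leq\dd$ and write $k^\dd=k^\ee\oplus k^{\dd-\ee}$. Let $P\subset G$ be the stabilizer of $k^\ee$, and $M=G_\ee\times G_{\dd-\ee}$ its Levi quotient. Let $\Gm$ act with weight $1$ on $k^\ee$ and weight $0$ on $k^{\dd-\ee}$. Its fixed locus in $E$ is $E^0=E_\ee\times E_{\dd-\ee}$, and its attracting locus is $E^+=\{x\mid xk^\ee\subset k^\ee\}$. We have maps
\[
[E^0/M]\xleftarrow{\ \kappa\ }[E^+/P]\xrightarrow{\ a\ }[E/G],
\]
with $a$ proper. Put
\[
\Ind_\ee=a_*\kappa^*,\qquad \Res_\ee=\kappa_*a^!,\qquad \Res'_\ee=\kappa_!a^* .
\]
Then $\Res_\ee$ is right adjoint to $\Ind_\ee$. Up to shift, $\Res_\ee$ and $\Res'_\ee$ are hyperbolic localizations. By (H1), $\Res'_\ee$ is isomorphic to $\Res_{\dd-\ee}$ up to a shift and the exchange of the two factors. We use the same notation for other quivers.

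Set $A'\star A''=\Ind_\ee(A'\boxtimes A'')$. The complex $L_\ud$ is a $\star$-product of skyscraper sheaves at the origins of spaces $E_{m\one_i}$. So a product of Lusztig complexes is a Lusztig complex.

\subsection{Action on singular supports}
We identify $T^*E^0$ with the fixed locus in $T^*E$, through the direct sum of representations.

\begin{lemma}\label{ss}
\begin{enumerate}
\item A point of $SS(\Ind_\ee A)$ satisfies $\mu=0$. It has a subrepresentation of dimension $\ee$ which, together with the quotient, gives a point of $SS(A)$.
\item $SS(\Res_\ee K)\subset SS(K)\cap T^*E^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply (S3) to the proper map $G\times^PE^+\to E$, and compute on the smooth cover $G\times E^+$. Up to conjugation, a point $(x,\xi)$ of $SS(\Ind_\ee A)$ has $x\in E^+$, $\mu(x,\xi)=0$ and $\xi|_{E^+}=\kappa^*\eta$ with $(\kappa x,\eta)\in SS(A)$. The last condition says that $\xi$ preserves $k^\ee$ and has diagonal part $\eta$.

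(2) Let $f$ be a function on an open set $U\subset E^0$ whose differential avoids $SS(K)\cap T^*E^0$. Let $\tilde f$ be its pull-back by the invariant linear projection $E\to E^0$. By (S2), the vanishing cycles of $K$ for $\tilde f$, at any value, vanish near $U$. Their support is closed and $\Gm$-stable, so it misses the points of $E^+$ lying over $U$. By (H2), $\Res_\ee K$ has no vanishing cycles for $f$. Now (S2) gives the inclusion.
\end{proof}

A point of $\mu^{-1}(0)$ lies in $\Lambda_\dd$ if and only if each of its composition factors is concentrated at one vertex and has $x=0$. Let $\DD_{\ee,\dd-\ee}\subset D^b_M(E^0)$ be defined by the condition $SS\subset\Lambda_\ee\times\Lambda_{\dd-\ee}$. By Lemma \ref{ss}, $\Ind_\ee$ maps $\DD_{\ee,\dd-\ee}$ to $\DD_\dd$, while $\Res_\ee$ and $\Res'_\ee$ map $\DD_\dd$ to $\DD_{\ee,\dd-\ee}$. In particular $L_\ud\in\DD_\dd$, which is the easy direction of Theorem \ref{main}.

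We say that a simple $F\in\DD_\dd$ \emph{occurs in an induction} if it is a constituent of $\Ind_\ee A$ for some $\ee\neq0,\dd$ and some $A\in\DD_{\ee,\dd-\ee}$.

\subsection{The Mackey filtration}
We need the following form of a standard computation.

\begin{lemma}\label{mackey}
The cone of the unit $A\to\Res_\ee\Ind_\ee A$ is an iterated extension of complexes of the form $\Ind_{(\cc,\ee-\cc)}A_\cc$, with $\cc\neq\ee$, $0\le\cc\leq\ee$ and $\ee-\cc\leq\dd-\ee$. Here the induction is that of the quiver $Q\sqcup Q$ in dimension $(\ee,\dd-\ee)$.
\end{lemma}

\begin{proof}
Let $\mathcal Z=[E^+/P]\times_{[E/G]}[E^+/P]$, with projections $p_1,p_2$. It classifies a representation $V$ with two subrepresentations $U_1,U_2$ of dimension $\ee$. By base change, $\Res_\ee\Ind_\ee A=(\kappa p_1)_*p_2^!\kappa^*A$. Filter this complex by the $!$-restrictions to the strata $\mathcal Z_\cc=\{\dim U_1\cap U_2=\cc\}$. The closed stratum $\mathcal Z_\ee$ is the diagonal, and it contributes the unit.

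Let $\mathcal Y_1$ classify the pair $(U_1,V/U_1)$ with the subrepresentations induced by $U_2$, and define $\mathcal Y_2$ symmetrically. Both map smoothly to the stack $\mathcal Y_0$ of the four common subquotients. The map $\mathcal Z_\cc\to\mathcal Y_1\times_{\mathcal Y_0}\mathcal Y_2$ only forgets the matrix blocks from $V/(U_1+U_2)$ to $U_1\cap U_2$. It is a vector bundle stack, so pulling back and pushing forward along it is a shift. By base change, the contribution of $\mathcal Z_\cc$ is obtained from a complex on $\mathcal Y_0$ by pulling back to $\mathcal Y_1$ and pushing forward to $[E^0/M]$. This is the stated induction.
\end{proof}

\section{The nilpotent variety}\label{sec:nil}

\subsection{A dimension estimate}
The following count, valid in every characteristic, follows Crawley-Boevey \cite[\S6]{CB}.

\begin{lemma}\label{dim}
We have $\dim\Lambda_\dd\leq\dim E_\dd$. If $Q$ has one vertex and at least two loops, the points of $\Lambda_\dd$ having two isomorphic composition factors form a subset of dimension less than $\dim E_\dd$.
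\end{lemma}

\begin{proof}
Let $V\in\Lambda_\dd$. A composition factor $S$ of $V$ is a simple module over the free algebra on the $g_i$ loops $\xi_\alpha$ at some vertex $i$. If its dimension is $n$, its isomorphism class varies in a family of dimension
\[
p_S=1+(g_i-1)n^2=1-\langle\dim S,\dim S\rangle .
\]
Build a filtration $0=V_0\subset\dots\subset V_r=V$ as follows. Choose a simple submodule $S_t$ of $V/V_{t-1}$, and let $V_t/V_{t-1}\simeq S_t^{m_t}$ be the sum of all submodules isomorphic to it. Put $z_t=m_{t'}$ if $S_t$ lies at a vertex with loops and $t'$ is the next index with $S_{t'}\simeq S_t$. In all other cases put $z_t=0$. Then
\[
\dim\Hom(S_t,V/V_t)\leq z_t.
\]
Indeed, if $t'$ exists, the $S_t$-isotypic socle of $V/V_t$ embeds in that of $V/V_{t'-1}$. At a vertex without loops this socle is zero, because $S_t$ has no self-extensions.

Let $V',V''$ satisfy $\mu=0$ and have dimensions $\dd',\dd''$. The extensions of $V''$ by $V'$ satisfying $\mu=0$ are governed by the complex
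\[
\bigoplus_i\Hom(V''_i,V'_i)\to\bigoplus_{i\to j\text{ in }\overline Q}\Hom(V''_i,V'_j)\to\bigoplus_i\Hom(V''_i,V'_i).
\]
The last cokernel is dual to $\Hom(V',V'')$. These extensions therefore form a stack of dimension $\dim\Hom(V',V'')-\langle\dd',\dd''\rangle-\langle\dd'',\dd'\rangle$.

Fix the $m_t$, the vectors $\dd_t=m_t\dim S_t$, and the pattern of isomorphisms among the $S_t$. There are finitely many choices. The corresponding part of $[\Lambda_\dd/G]$ has dimension at most
\[
\sum_Sp_S-\sum_tm_t^2+\sum_tm_tz_t-\sum_{s\neq t}\langle\dd_s,\dd_t\rangle
=-\langle\dd,\dd\rangle+\sum_S\Big(p_S(1-q_S)+\sum_{S_t\simeq S}m_tz_t\Big).
\]
Here $S$ runs over the distinct factors, and $q_S=\sum_{S_t\simeq S}m_t^2$. At a vertex without loops the term indexed by $S$ is zero. Otherwise $\sum_{S_t\simeq S}m_tz_t\leq q_S-1$, because the Tits form of type $A$ is positive definite. The term is then at most $(p_S-1)(1-q_S)\leq0$. It is negative if $g_i\geq2$ and $S$ is repeated.
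\end{proof}

\subsection{Simple objects on a product}

\begin{lemma}\label{product}
Suppose that $\DD_\ee$ has finitely many simple objects. Then every simple $A\in\DD_{\ee,\ee'}$ is of the form $A'\boxtimes A''$, with $A'\in\DD_\ee$ and $A''\in\DD_{\ee'}$.
\end{lemma}

\begin{proof}
Let $U$ be a smooth dense open subset of the closure of the image of the support of $A$ in $E_{\ee'}$, and let $n=\dim U$. Let $A_U$ be the restriction of $A$ to $E_\ee\times U$; it is simple. Let $C\subset T^*U$ be the set of covectors all of whose lifts to $T^*E_{\ee'}$ lie in $\Lambda_{\ee'}$. By (S3), $SS(A_U)\subset\Lambda_\ee\times C$. The set $C$ is closed and conical, and $\dim C\leq n$ by Lemma \ref{dim}. After shrinking $U$, it lies in the zero section.

The fibres $E_\ee\times\{y\}$ are now non-characteristic. After shrinking $U$ again, each restriction $A_y[-n]$ is a nonzero perverse sheaf in $\DD_\ee$. By generic base change, we may also assume that for each of the finitely many simple $A'\in\DD_\ee$ the complex
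\[
\mathrm{pr}_{2*}\mathcal{H}om(\mathrm{pr}_1^*A',A_U[-n])
\]
has lisse cohomology and has stalks $R\!\Hom(A',A_y[-n])$. It lies in degrees $\geq0$, and for some $A'$ its cohomology sheaf $\mathscr H$ in degree $0$ is nonzero. This gives a nonzero map $A'\boxtimes\mathscr H[n]\to A_U$.

As $\kk$ is algebraically closed, an external product of simple objects is simple. Hence $A\simeq A'\boxtimes A''$, where $A''$ is the intermediate extension of a composition factor of $\mathscr H[n]$. By (S4), $SS(A'')\subset\Lambda_{\ee'}$. Restricting $A$ to $\{x\}\times E_{\ee'}$, where $A'_x\neq0$, shows that $A''$ is equivariant.
\end{proof}

\section{Proof of the main theorem for quivers with one vertex}\label{sec:one}

\begin{proposition}\label{onevertex}
If $Q$ has one vertex and $g$ loops, the complexes $L_\ud$ generate $\DD_\dd$ as a triangulated category.
\end{proposition}

\begin{proof}
For $g=0$ the only simple object is the constant sheaf on a point, which is $L_{(\dd)}$. Let $g\geq1$. A flag-type $\ud$ determines a parabolic subgroup $P$, with Lie algebra $\pp$ and nilradical $\nn$. The map $\pi_\ud$ is $G\times^P\nn^g\to E$; call its image $E_\ud$.

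Let $\mathcal O$ be the Richardson orbit of $\pp$. For $\GL_d$, in any characteristic, the map $G\times^P\nn\to\overline{\mathcal O}$ is an isomorphism over $\mathcal O$, and $[\pp,y]=\nn$ for $y\in\mathcal O\cap\nn$. So $\pi_\ud$ is an isomorphism over the open set
\[
E^\circ_\ud=\{x\in E_\ud\mid x_\alpha\in\mathcal O\text{ for some }\alpha\}.
\]
The complement of its preimage has codimension at least $g$, and $\dim E_\ud=(g+1)\dim\nn$. Thus $\IC(E_\ud)$ occurs exactly once in $L_\ud$, and all other constituents have smaller support. By induction on the support, it suffices to prove that every simple $F\in\DD_\dd$ is some $\IC(E_\ud)$.

For $g=1$ this holds because $F$ is supported on the nilpotent cone, whose orbits are all Richardson and have connected stabilizers. Let $g\geq2$.

We first show that each irreducible component $C$ of $SS(F)$ projects onto some $E_\ud$. We have $\dim C=gd^2$. By Lemma \ref{dim}, a general point of $C$ has pairwise non-isomorphic composition factors. For a given $\ud$, put
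\[
Z=\{(x,\xi)\in\nn^g\times\pp^g\mid\mu(x,\xi)=0\}.
\]
Let $Z'\subset Z$ be the open set where $\mu(-,\xi):\nn^g\to\nn$ is onto. It is a vector bundle over an open subset of $\pp^g$, so $G\times^PZ'$ is irreducible of dimension $gd^2$. Filtering $\nn$ by blocks shows that $Z'$ contains every point of $Z$ whose diagonal blocks are pairwise non-isomorphic simple modules. Hence $C=\overline{G\cdot Z'}$ for some $\ud$.

The open set $Z''\subset Z$ where $x_1\in\mathcal O$ is a vector bundle over a dense open subset of $\nn^g$. It meets $Z'$: take $x_1\in\mathcal O\cap\nn$, take $\xi_2$ diagonal with distinct eigenvalues, and let all other matrices be zero. So $Z'$ dominates $\nn^g$, and $C$ projects onto $E_\ud$.

In particular the support of $F$ is some $E_\ud$. Remove from $E_\ud^\circ$ all the $E_{\ud'}\subsetneq E_\ud$, which have codimension at least $g+1$. On the remaining smooth variety, every component of the singular support of $F$ dominates the base, and so is the zero section. Thus $F$ is a shifted local system there. By purity of the branch locus, this local system extends to an equivariant local system on $G\times^P\nn^g$. A cocharacter of $P$ contracts $\nn^g$ to the origin, so by (H1) the local system is constant on $\nn^g$. As $P$ is connected, it is trivial. Hence $F=\IC(E_\ud)$.
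\end{proof}

\section{Vanishing cycles on the tripled quiver}\label{sec:van}

\subsection{A complex computing morphisms}
Let $N=\dim E$ and $W=E\times E\times E^*$. This is the representation space of the quiver having two copies of each arrow of $Q$ and one copy of its opposite. Consider the invariant function
\[
f(x,y,\xi)=\sum_\alpha\Tr\big(\xi_\alpha(x_\alpha-y_\alpha)\big).
\]
With $\phi_f$ the functor of unipotent vanishing cycles (V), put
\[
\Theta(F,B)=\phi_f(\mathbb DF\boxtimes B\boxtimes\kk_{E^*})\in D^b_G(W)\qquad\text{for }F,B\in D^b_G(E).
\]

\begin{lemma}\label{theta}
The following hold, and the isomorphisms are natural in $B$.
\begin{enumerate}
\item $\Theta(F,B)$ is supported on $\{(x,x,\xi)\mid(x,\xi)\in SS(B)\}$.
\item If $F$ is perverse and $B\in\pD^{\geq0}$, then $\Theta(F,B)\in\pD^{\geq N}$.
\item $\Res_\ee\Theta(F,B)\simeq\Theta(\mathbb D\Res_\ee\mathbb DF,\Res_\ee B)$ up to shift.
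\item $H^0(W,\Theta(F,B))=\Hom_{D^b(E)}(F,B)$ and $H^0_G(W,\Theta(F,B))=\Hom_{D^b_G(E)}(F,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $df=(\xi,-\xi,x-y)$, so (1) follows from (S2) and (S4). Part (2) is the t-exactness of $\phi_f$. Part (3) follows from (H2) and the K\"unneth formula.

For (4), let $\pi:W\to E\times E$ be the projection, $\Delta$ the diagonal of $E\times E$, and $K=\mathbb DF\boxtimes B$. Let $u$ and $v$ be the inclusions of $\{f=0\}$ and $\{f\neq0\}$. Apply (H1) to the dilation of $\xi$. This gives $\pi_*u_*u^*\pi^*K=K$ and $\pi_*v_!v^*\pi^*K=0$. The first equality yields a triangle
\[
\pi_*\Theta(F,B)\to K\to\pi_*\psi_f\pi^*K\to .
\]
The second yields $\pi_*u_*u^*v_*v^*\pi^*K=\pi_*v_*v^*\pi^*K$. This complex is killed by $\Delta^!$, since the image of $\pi v$ misses $\Delta$. By (V), the nilpotent endomorphism $T-1$ of $\Delta^!\pi_*\psi_f\pi^*K$ is then invertible, so this complex is zero. By (1), $\pi_*\Theta(F,B)$ is supported on $\Delta$. Therefore
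\[
\pi_*\Theta(F,B)=\Delta_*\Delta^!K=\Delta_*\mathcal Hom(F,B)
\]
in the equivariant category, and (4) follows.
\end{proof}

\subsection{Strata controlled by restriction}\label{strata}
Fix a vertex $i$ with $d_i>0$. We use two stratifications.
\begin{itemize}
\item[(A)] Stratify $W\times(k^{d_i}\setminus0)$ by the dimension $\ee$ of the subrepresentation of $w$ generated by the vector $v$.
\item[(B)] Stratify $W$ by the dimension $\ee$ of the subrepresentation generated by $\bigoplus_{j\neq i}k^{d_j}$.
\end{itemize}
In both cases the stratum indexed by $\ee$ is
\[
Z_\ee=G\times^P(W^+\times_{W^0}Z^0_\ee).
\]
In case (A), $Z^0_\ee$ is the open set of $(w',w'',v)\in W^0\times k^{e_i}$ such that $v\neq0$ generates $w'$. In case (B), it is the open set of $(w',w'')\in W^0$ such that the spaces at the vertices $j\neq i$ generate $w'$.

Let $\jmath$ be the inclusion of $Z_\ee$, and let $\tilde\kappa:Z_\ee\to G\times^PZ^0_\ee$ be the projection. Let $\Theta\in D^b_G(W)$, pulled back to the product in case (A). The unipotent radical of $P$ acts trivially on $Z^0_\ee$, so $D^b_G(G\times^PZ^0_\ee)=D^b_M(Z^0_\ee)$. Base change along the smooth map $\sigma:Z^0_\ee\to W^0$ gives, up to shifts and naturally in $\Theta$,
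\begin{equation}\label{stratum}
\tilde\kappa_*\jmath^!\Theta\simeq\sigma^*\Res_\ee\Theta,\qquad
\tilde\kappa_!\jmath^*\Theta\simeq\sigma^*\Res'_\ee\Theta .
\end{equation}

\subsection{Evanescent functors}
Fix an object $F\in\DD_\dd$ and a triangulated subcategory $\II\subset\DD_\dd$. Call a morphism \emph{admissible} if its cone lies in $\II$. Admissible morphisms are stable under composition.

Call an additive functor $h$ from $\DD_\dd$ to an abelian category \emph{evanescent} if, for every admissible $F\to B$, there is an admissible $b:B\to B'$ with $h(b)=0$. Subfunctors and quotients of evanescent functors are evanescent. If $h'\to h\to h''$ is exact and $h',h''$ are evanescent, then so is $h$: compose a morphism killed by $h''$ with one killed by $h'$.

\begin{lemma}\label{evan}
Suppose that $\II$ contains $\Ind_\ee\DD_{\ee,\dd-\ee}$. Then any additive functor of $B$ that factors through $\Res_\ee\Theta(F,B)$ is evanescent.
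\end{lemma}

\begin{proof}
Let $b:B\to B'$ be the map to the cone of the counit $\Ind_\ee\Res_\ee B\to B$. It is admissible. The functor $\Res_\ee$ turns the counit into a split epimorphism, so $\Res_\ee(b)=0$. Now apply Lemma \ref{theta}(3).
\end{proof}

\subsection{The basic inequality}

\begin{proposition}\label{inequality}
Let $\dd\neq0$, and let $F\in\DD_\dd$ be a simple object which does not occur in an induction. Then
\[
1-\langle\dd,\dd\rangle\leq\sum_{i\in I}\dim\big(\mathfrak{gl}_{d_i}^{\,g_i}\git\GL_{d_i}\big).
\]
\end{proposition}

\begin{proof}
Denote the right-hand side by $m$, and put $\gamma=\dim G$. Let $\II\subset\DD_\dd$ consist of the complexes of which $F$ is not a constituent. It is triangulated, and it contains $\Ind_\ee\DD_{\ee,\dd-\ee}$ for all $\ee\neq0,\dd$. We regard $\Theta=\Theta(F,-)$ as a functor on $\DD_\dd$.

Let $q:W\to Y=W\git G$ be the affine quotient. A representation and its semisimplification have the same image in $Y$. By Lemma \ref{theta}(1), the support of $\Theta$ therefore lies over a fixed closed subset of $Y$ of dimension at most $m$.

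For a triangulated functor $R:\DD_\dd\to D^b(Y)$, write $R\succeq n$ if $\pH^jR$ is evanescent for all $j<n$. If $F\to B$ is admissible, then ${}^p\tau_{<0}B\in\II$, so $B\to{}^p\tau_{\geq0}B$ is admissible. Hence $R\succeq n$ whenever $R$ sends $\pD^{\geq0}$ into $\pD^{\geq n}$.

\emph{Step 1: Artin vanishing.} The map $q$ is affine, so $q_!$ is left t-exact. By Lemma \ref{theta}(2), $q_!\Theta\succeq N$. Choose $i$ with $d_i>0$. Let $\tilde\Theta$ be the pull-back of $\Theta$ to $W\times(k^{d_i}\setminus0)$, and $\tilde q$ the map from this product to $Y$. Since $H^*_c(k^{d_i}\setminus0)$ lies in degrees $\geq1$,
\[
\tilde q_!\tilde\Theta\succeq N+1 .
\]

\emph{Step 2: removing the other strata.} Let $q^\circ$ and $\Theta^\circ$ be the restrictions of $\tilde q$ and $\tilde\Theta$ to the open stratum $Z_\dd$ of (A). On any other stratum we have $\ee\neq0,\dd$, and $\tilde q$ factors through $\tilde\kappa$. Recall that $\Res'_\ee$ is a shift of $\Res_{\dd-\ee}$. By \eqref{stratum} and Lemma \ref{evan}, all perverse cohomology functors of the contributions of these strata to $\tilde q_!\tilde\Theta$ and to $\tilde q_*\tilde\Theta$ are evanescent. So for every $n$,
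\begin{equation}\label{remove}
\tilde q_!\tilde\Theta\succeq n\iff q^\circ_!\Theta^\circ\succeq n,\qquad
\tilde q_*\tilde\Theta\succeq n\iff q^\circ_*\Theta^\circ\succeq n .
\end{equation}

\emph{Step 3: properness.} The set $Z_\dd$ of pairs $(w,v)$ with $v$ a cyclic vector is the semistable locus in $W\times k^{d_i}$ for a determinant character. Its quotient $H$ is a noncommutative Hilbert scheme, and the map $h:H\to(W\times k^{d_i})\git G=Y$ is projective \cite{Ki}. The quotient map $\rho:Z_\dd\to H$ is a $G$-torsor, trivialized Zariski locally by choosing paths which carry $v$ to a basis. By equivariance $\Theta^\circ=\rho^*\Theta_H$. Put
\[
R=h_!\Theta_H=h_*\Theta_H .
\]

As $G$ is connected, the cohomology sheaves of $\rho_!\kk$ are constant, with stalks $H^j_c(G)$. These vanish for $j<\gamma$, and $H^\gamma_c(G)=\kk$. The projection formula gives a triangle of functors
\[
R[-\gamma]\to q^\circ_!\Theta^\circ\to R'\to,
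\]
where $R'$ is an iterated extension of functors $R[-j]$ with $j>\gamma$. We have $R\succeq n$ for $n\ll0$. Suppose that $R\succeq n$ with $n+\gamma\leq N$. In the exact sequence
\[
\pH^{n+\gamma-1}R'\to\pH^nR\to\pH^{n+\gamma}q_!^\circ\Theta^\circ,
\]
the first term is evanescent by assumption. The last is evanescent by Step 1 and \eqref{remove}. So $R\succeq n+1$. By induction, $R\succeq N+1-\gamma$.

In the same way, $q^\circ_*\Theta^\circ=h_*(\Theta_H\otimes\rho_*\kk)$ is an iterated extension of functors $R[-j]$ with $j\geq0$. Hence $q^\circ_*\Theta^\circ\succeq N+1-\gamma$. Since $q_*\Theta$ is a direct summand of $\tilde q_*\tilde\Theta$, \eqref{remove} gives
\[
q_*\Theta\succeq N+1-\gamma=1-\langle\dd,\dd\rangle .
\]

\emph{Step 4: conclusion.} The functor $H^0(W,\Theta)$ has a filtration whose graded pieces are subquotients of $H^{-j}(Y,\pH^jq_*\Theta)$. These vanish unless $|j|\leq m$, by the bound on the support. Suppose that $m<1-\langle\dd,\dd\rangle$. Then $H^0(W,\Theta)=\Hom_{D^b(E)}(F,-)$ is evanescent. Applying this to the identity of $F$, we find an admissible $F\to B$ which is zero in $D^b(E)$. Then $F$ is a constituent of its cone, contrary to the definition of $\II$.
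\end{proof}

\subsection{From constituents to generation}
Fix a vertex $i$ with $d_i>0$ and $\dd\neq d_i\one_i$. For a representation $w$ of the doubled or tripled quiver, let $\varepsilon(w)$ be the codimension of the subrepresentation generated by the spaces at the vertices $j\neq i$. This function is upper semicontinuous and additive on direct sums. Let $\DD^{r}\subset\DD_\dd$ consist of the complexes $K$ with $\varepsilon\geq r$ on $SS(K)$. It is triangulated and closed under summands, and it is zero for $r>d_i$.

\begin{proposition}\label{generation}
Let $1\leq r\leq d_i$, $\ee=\dd-r\one_i$ and $K\in\DD^r$. Then the cone $C$ of the counit $\Ind_\ee\Res_\ee K\to K$ lies in $\DD^{r+1}$. Consequently $\DD^1$ is generated, as a triangulated category, by the subcategories $\Ind_{\dd-r\one_i}\DD_{\dd-r\one_i,\,r\one_i}$ with $1\leq r\leq d_i$.
\end{proposition}

\begin{proof}
By Lemma \ref{ss}(1), $\Ind_{\dd-t\one_i}\DD_{\dd-t\one_i,\,t\one_i}\subset\DD^t$ for all $t$. In particular $C\in\DD^r$.

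Call a complex on $E_\ee\times E_{r\one_i}$ \emph{negligible} if $\varepsilon(w')\geq1$ for all $(w',w'')$ in its singular support. By the triangle identity, $\Res_\ee C$ is a shift of the cone of the unit $\Res_\ee K\to\Res_\ee\Ind_\ee\Res_\ee K$. The vectors $\cc$ of Lemma \ref{mackey} are here of the form $\ee-t\one_i$ with $t\geq1$. So $\Res_\ee C$ is negligible, by Lemma \ref{ss}(1). Moreover $\Res_\ee$ sends $\DD^{r+1}$ to negligible complexes, by Lemma \ref{ss}(2) and the equality $\varepsilon(w'\oplus w'')=\varepsilon(w')+r$.

We now use evanescence with respect to the object $C$ and the subcategory $\II=\DD^{r+1}$. If $C\to B$ is admissible, then $B\in\DD^r$ and $\Res_\ee B$ is negligible. Compute $H^*_G(W,\Theta(C,B))$ from the $!$-restrictions to the strata $\{\varepsilon=t\}$ of (B).
\begin{itemize}
\item The strata with $t<r$ contribute zero, since $\Theta(C,B)$ vanishes on the open set $\{\varepsilon<r\}$ by Lemma \ref{theta}(1).
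\item The stratum $t=r$ contributes zero by \eqref{stratum}. Indeed, by Lemma \ref{theta}(1) and (3), $\Res_\ee\Theta(C,B)$ vanishes on $Z^0_\ee=\{\varepsilon(w')=0\}$.
\item The strata with $t>r$ give evanescent functors, by \eqref{stratum} and Lemma \ref{evan}.
\end{itemize}
So $\Hom_{D^b_G(E)}(C,-)$ is evanescent, and some zero morphism $C\to B$ is admissible. Its cone $B\oplus C[1]$ lies in $\DD^{r+1}$, and hence so does $C$. The last assertion follows by descending induction on $r$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We may assume that $d_i>0$ for all $i$. By Section \ref{sec:one}, we may assume that $Q$ has at least two vertices. Let $s_i$ be the sum, over the arrows joining $i$ to another vertex $j$, of the dimensions $d_j$.

\subsection{Two lemmas on vertices with few neighbours}

\begin{lemma}\label{real}
If $g_i=0$ and $s_i<2d_i$, every simple $F\in\DD_\dd$ occurs in an induction.
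\end{lemma}

\begin{proof}
We prove that $F$ is a constituent of $\Ind_\ee\Res'_\ee F$ for some $\ee\neq0,\dd$. By (F1), this property is invariant under partial Fourier transforms. We will not need to know how these transforms act on singular supports. Let $F'$ be the transform of $F$ for the orientation in which $i$ is a sink. Let $F''$ be the transform of $F'$ for the orientation in which $i$ is a source. In setting (C), the first transform is defined because $\Tr(x_\alpha\xi_\alpha)=0$ on $\Lambda_\dd$, and the second because $F'$ is $\GL_{d_i}$-equivariant. Put $s=s_i$.

In the sink orientation, the arrows at $i$ form a map $k^s\to k^{d_i}$. Let $r$ be its minimal corank on the support of $F'$. Suppose that $r>0$, and put $\ee=\dd-r\one_i$. Then $E^+=E^0$, so $\Ind_\ee\Res'_\ee F'$ is a shift of $a_*a^*F'$. The proper map $a$ is bijective over the locus of corank $r$. So $a_*a^*F'$ agrees with $F'$ on the open set of corank at most $r$, and $F'$ is one of its constituents. Dually, we are done if the map $k^{d_i}\to k^s$ is nowhere injective on the support of $F''$. It remains to prove that this last condition holds when $r=0$.

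Suppose then that $r=0$, and put $n=s-d_i$, so that $0\leq n\leq d_i-1$. Taking kernels identifies the quotient of the surjective locus by $\GL_{d_i}$ with $X=\Gr(n,k^s)\times E'$, where $E'$ is the space of the remaining arrows. The sheaf $F'$ descends to a simple perverse sheaf $A$ on $X$. Consider
\[
X\xleftarrow{\ u\ }\{(U\subset U^+)\}\times E'\xrightarrow{\ v\ }X'=\Gr(n+1,k^s)\times E' .
\]
The map $u$ is a $\mathbf P^{d_i-1}$-bundle and $v$ is a $\mathbf P^n$-bundle. The relative tangent bundle $T_v=\Hom(U,U^+/U)$ restricts to $\mathcal O(-1)^{\oplus n}$ on the fibres of $u$. Let $\eta=c_1(U^+/U)$, and consider the composite
\[
A\to u_*u^*A\to u_*v^*v_*u^*A[2n]\to u_*u^*A[2n]\xrightarrow{\eta^{d_i-1-n}}u_*u^*A[2d_i-2]\to A .
\]
The unlabelled arrows are adjunction maps. By the self-intersection formula for the diagonal of $v$, the second and third compose to multiplication by $c_n(T_v)$. The whole composite is therefore multiplication by
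\[
\int_{\mathbf P^{d_i-1}}c_n(T_v)\,\eta^{d_i-1-n}=\pm1 .
\]
So $A$ is a shifted summand of $u_*v^*(v_*u^*A)$, for any coefficients. This is the splitting familiar from $\mathfrak{sl}_2$-categorification \cite{CR}.

The variety $X'$ is the quotient of the surjective locus in dimension $\dd-\one_i$. Pull $v_*u^*A$ back to that locus and extend by zero, obtaining an equivariant complex $A_1$. On the surjective locus, $\kk\star A_1=\Ind_{\one_i}(\kk\boxtimes A_1)$ descends to $u_*v^*v_*u^*A$. Hence $F'$ is a constituent of a complex in the image of $\Ind_{\one_i}$. By (F1), so is $F''$. Every point of its support thus has a subrepresentation of dimension $\one_i$, which means that $k^{d_i}\to k^s$ is not injective.
\end{proof}

\begin{lemma}\label{leaf}
Suppose that $s_i=1$, and that $g_i=1$ or $d_i=1$. Then every simple $F\in\DD_\dd$ occurs in an induction.
\end{lemma}

\begin{proof}
A single arrow joins $i$ to the rest of the quiver, and its other end has dimension one. Passing to dual representations if necessary, we may assume that it points to $i$. It is then a vector $v\in k^{d_i}$. Put $\dd'=\dd-d_i\one_i$. The loops at $i$ are nilpotent on the support of $F$, and so they vanish if $d_i=1$. In both cases $F$ is supported on $\mathcal N\times E_{\dd'}$, where
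\[
\mathcal N=\{(y,v)\in\mathfrak{gl}_{d_i}\times k^{d_i}\mid y\text{ is nilpotent}\}
\]
is the enhanced nilpotent cone.

By \cite[Propositions 2.3, 2.8 and 3.3]{AH}, $\GL_{d_i}$ has finitely many orbits on $\mathcal N$, and the stabilizers are connected. Moreover each orbit closure is resolved by a variety
\[
\{(y,v,U_\bullet)\mid yU_t\subset U_{t-1}\text{ for all }t,\ v\in U_{t_0}\},
\]
for a suitable flag-type and index $t_0$.

It follows that $F=\IC(\overline{\mathcal O})\boxtimes F_1$ for an orbit $\mathcal O$ and a simple perverse sheaf $F_1$. Restriction to $\{0\}\times E_{\dd'}$ shows that $F_1$ is equivariant. By (S4), $SS(F)$ contains $\{0\}\times SS(F_1)$, so $F_1\in\DD_{\dd'}$. Let $\ud_1$ and $\ud_2$ be the types of the flags induced on $U_{t_0}$ and on $k^{d_i}/U_{t_0}$. Then $L_{\ud_1}\star F_1\star L_{\ud_2}$ is the external product of $F_1$ with the direct image of the constant sheaf of the resolution. So $F$ is one of its constituents.
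\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{occurs}
If the support of $\dd$ has at least two vertices, every simple $F\in\DD_\dd$ occurs in an induction.
\end{proposition}

\begin{proof}
If some $s_i$ is zero, then $\Ind_{d_i\one_i}$ is the identity functor and there is nothing to prove. Assume that all $s_i\geq1$ and that $F$ does not occur in an induction. We have
\[
1-\langle\dd,\dd\rangle=1+\sum_i(g_i-1)d_i^2+\frac12\sum_id_is_i,\qquad
\dim\big(\mathfrak{gl}_{d_i}^{\,g_i}\git\GL_{d_i}\big)=(g_i-1)d_i^2+c_i,
\]
where $c_i=d_i^2$ if $g_i=0$, $c_i=d_i$ if $g_i=1$, and $c_i=1$ if $g_i\geq2$. By Proposition \ref{inequality}, some vertex satisfies $d_is_i<2c_i$. If $g_i=0$, this says $s_i<2d_i$. If $g_i=1$, it says $s_i=1$. If $g_i\geq2$, it says $d_i=s_i=1$. Each case contradicts Lemma \ref{real} or Lemma \ref{leaf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
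Let $\mathcal T_\dd\subset\DD_\dd$ be the triangulated subcategory generated by the $L_\ud$. We prove that $\mathcal T_\dd=\DD_\dd$ by induction on $\sum_id_i$. By Proposition \ref{onevertex}, we may assume that the support of $\dd$ has at least two vertices.

Let $\ee\neq0,\dd$. By induction, $\DD_\ee$ is generated by finitely many complexes, so it has finitely many simple objects. By Lemma \ref{product} and the induction hypothesis, $\DD_{\ee,\dd-\ee}$ is generated by external products of Lusztig complexes. Hence
\begin{equation}\label{indT}
\Ind_\ee\DD_{\ee,\dd-\ee}\subset\mathcal T_\dd .
\end{equation}

Let $F\in\DD_\dd$ be simple. By Proposition \ref{occurs} and \eqref{indT}, it is a constituent of some $L_\ud$. Let $i$ be the vertex carrying the last step of $\ud$. By Lemma \ref{ss}(1), every point of $SS(F)\subset SS(L_\ud)$ has a nonzero quotient concentrated at $i$. So $F\in\DD^1$ for this vertex. Proposition \ref{generation} and \eqref{indT} give $F\in\mathcal T_\dd$. By (S1) the simple objects generate $\DD_\dd$, so $\mathcal T_\dd=\DD_\dd$.

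The statement on composition factors follows from (S1). The statement on direct summands follows from the decomposition theorem \cite{BBD}.
\end{proof}

\section{The dual nilpotent variety and change of fields}\label{sec:cons}

\subsection{Proof of Theorem \ref{dual}}
Let $\Phi$ be the Fourier transform reversing all arrows. It sends $L^1_\ud$ to a shift of the Lusztig complex $L_\ud$ of $Q^{\mathrm{op}}$. The identification $T^*E\simeq T^*E^*$ sends $\Lambda^1_\dd$ to the variety $\Lambda_\dd$ of $Q^{\mathrm{op}}$. Monodromic complexes form a triangulated subcategory containing the $L^1_\ud$, and on it $\Phi$ preserves singular supports by (F2). The first assertion now follows from Theorem \ref{main} for $Q^{\mathrm{op}}$.

The function $\sum_\alpha\Tr(x_\alpha\xi_\alpha)$ vanishes on $\Lambda^1_\dd$. So in setting (C) monodromicity is automatic, by (F1). If the support of $\dd$ carries no loop, then $\Lambda^1_\dd=\Lambda_\dd$ and $L^1_\ud=L_\ud$, and Theorem \ref{main} applies directly.

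Finally, work in setting (P), and let $\alpha$ be a loop at a vertex of the support. Tensor some $L^1_\ud$ with the pull-back of an Artin--Schreier local system by the invariant function $\Tr x_\alpha$. The result is equivariant and has the same singular support. Consider the point with $x_\alpha=\mathrm{diag}(1,0,\dots,0)$ and all other arrows zero. On its dilation orbit, the cohomology sheaf of degree $0$ is a nonzero sum of Artin--Schreier sheaves, which is not tame. So this complex is not monodromic.\qed

\subsection{Proof of Corollary \ref{count}}
(1) Let $R$ be the ring of Witt vectors of $k$, and $k'$ an algebraic closure of its fraction field. The complexes $L_\ud$ are defined over $R$. They are universally locally acyclic over $R$, being proper direct images of constant sheaves on smooth $R$-schemes.

Over each of the bases $R$, $k$ and $k'$, the groups $\Hom(L_\ud,L_{\ud'}[n])$ are equivariant Borel--Moore homology groups of the fibre product of $\pi_\ud$ and $\pi_{\ud'}$. The relative position of the two flags stratifies this fibre product into vector bundles over spaces $G/(P\cap P')$, with $P,P'$ parabolic. By relative purity, each stratum contributes a shift of the cohomology of the classifying stack of a product of general linear groups. This cohomology is the same over the three bases. Hence restriction from $R$ to $k$, and from $R$ to $k'$, gives equivalences between the triangulated categories generated by the $L_\ud$.

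By local acyclicity, the resulting equivalence from $k'$ to $k$ is given by nearby cycles, so it is t-exact. Base change and the comparison theorem \cite[\S6.1]{BBD} identify, t-exactly, the categories generated by the $L_\ud$ over $k'$, $\overline{\mathbf Q}$ and $\C$. Theorem \ref{main} finishes the proof.

(2) By (1) we may work in setting (C). For $\kk=\C$, the simple objects of $\DD_\dd$ are the Lusztig sheaves, by Theorem \ref{main}. Hennecart \cite{H2} proves that the characteristic cycle map $CC$ is an isomorphism from their Grothendieck group onto the free abelian group on the components of $\Lambda_\dd$.

For any $\kk$, the classes $[L_\ud]$ span $K_0(\DD_\dd)$, again by Theorem \ref{main}. A linear relation among them for complex coefficients also holds for rational coefficients. It then holds for $\kk$, by modular reduction if $\operatorname{char}\kk>0$, and by extension of scalars. We obtain a surjection
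\[
K_0(\DD_\dd,\C)\to K_0(\DD_\dd,\kk),\qquad[L_\ud]\mapsto[L_\ud].
\]
It commutes with $CC$, which depends only on the Euler characteristics of stalks. Since $CC$ is bijective on the source, it is bijective on the target.\qed

\appendix
\section{Singular supports, vanishing cycles and Fourier transforms}

\subsection{Singular supports}
Let $K$ be a constructible complex on a smooth connected variety $X$.
\begin{itemize}
\item[(S1)] $SS(K)$ is closed and conical, its components have dimension $\dim X$, and it projects onto the support of $K$. It is the union of the singular supports of the constituents of $K$. It lies in the zero section if and only if $K$ has lisse cohomology sheaves.
\item[(S2)] $SS(K)$ is the closure of the set of pairs $(x,df(x))$, where $f$ is a regular function near $x$ such that the full vanishing cycles of $K$ for $f-f(x)$ are nonzero at $x$.
\item[(S3)] The singular support of a proper direct image, or of a non-characteristic inverse image, is contained in the transform of $SS(K)$ by the cotangent correspondence. Equality holds for direct images by closed immersions and for smooth inverse images.
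\item[(S4)] $SS(K\boxtimes K')=SS(K)\times SS(K')$.
\end{itemize}
For setting (C), see \cite[Chapters V, VIII and IX]{KS}. In setting (P) with finite coefficients, see \cite{Be} for (S1)--(S3) and \cite{Sa} for (S4). The $\ell$-adic case follows from \cite[\S1.5]{Ba}, where it is shown in particular that a perverse sheaf has the same singular support as the reduction of any torsion-free perverse integral model.

\subsection{Vanishing cycles and hyperbolic localization}
\begin{itemize}
\item[(V)] Let $f:X\to\mathbf A^1$, and let $u,v$ be the inclusions of $\{f=0\}$ and of its complement. The unipotent nearby cycles $\psi_fK$, viewed on $X$, have a monodromy $T$ with $T-1$ nilpotent. There are triangles
\[
u_*u^*v_*v^*K\to\psi_fK\xrightarrow{T-1}\psi_fK\to,\qquad \phi_fK\to u_*u^*K\to\psi_fK\to .
\]
The functor $\phi_f$ is perverse t-exact, and it is a direct summand of the full vanishing cycles. These functors commute with smooth pull-back, so they are defined equivariantly when $f$ is invariant. See \cite{Be0}.
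\item[(H1)] Let $\Gm$ act linearly on the fibres of a vector bundle $X\to X^0$, with no zero weight. Let $\iota_\pm$ be the inclusions of the attracting and repelling subbundles, and $\kappa_\pm$ their projections to $X^0$. On equivariant complexes, $\kappa_{+*}\iota_+^!\simeq\kappa_{-!}\iota_-^*$. In particular, if all weights are positive, direct image to $X^0$ is restriction to the zero section. See \cite{Br,Ri}.
\item[(H2)] The functor in (H1) commutes with the full and the unipotent vanishing cycles of invariant functions \cite{Ri}. This is formal in either setting, because one side of (H1) commutes with $*$-direct images under base change over $\mathbf A^1$, and the other with $*$-inverse images.
\end{itemize}

\subsection{Fourier transforms}
We use the Fourier--Deligne transform \cite{La} in setting (P) and the Fourier--Sato transform \cite{KS} in setting (C).
\begin{itemize}
\item[(F1)] The transform reversing a set $\Omega'$ of arrows is a perverse t-exact equivalence of equivariant categories. It commutes up to shift with $\Ind_\ee$ and $\Res'_\ee$; this follows from its compatibility with linear maps and base change, as in \cite[\S5]{Lu2}. In setting (C) one restricts to complexes which are monodromic for the dilation of the arrows in $\Omega'$. By \cite[Proposition 5.4.5]{KS}, these include all complexes on whose singular support $\sum_{\alpha\in\Omega'}\Tr(x_\alpha\xi_\alpha)$ vanishes.
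\item[(F2)] The Fourier transform of a monodromic complex on a vector space $V$ has the same singular support, under the identification $T^*V\simeq T^*V^*$. This is \cite[Theorem 5.5.5]{KS} in setting (C) and \cite[Theorem 1.2]{Zh} in setting (P).
\end{itemize}

\begin{thebibliography}{FLX}
\bibitem[AH]{AH} P. Achar, A. Henderson, \emph{Orbit closures in the enhanced nilpotent cone}, Adv. Math. 219 (2008).
\bibitem[Ba]{Ba} O. Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.
\bibitem[Be1]{Be0} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987).
\bibitem[Be2]{Be} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev, \emph{Etingof conjecture for quantized quiver varieties}, arXiv:1309.1716.
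\bibitem[Bo]{Bo} T. Bozec, \emph{Quivers with loops and generalized crystals}, Compos. Math. 152 (2016).
\bibitem[BSV]{BSV} T. Bozec, O. Schiffmann, E. Vasserot, \emph{On the number of points of nilpotent quiver varieties over finite fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[Br]{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[CR]{CR} J. Chuang, R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. 325 (2003).
\bibitem[Da]{Da} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).
\bibitem[FLX]{FLX} J. Fang, Y. Lan, J. Xiao, \emph{On singular supports of Lusztig's perverse sheaves}, arXiv:2401.02770.
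\bibitem[H1]{H1} L. Hennecart, \emph{Microlocal characterization of Lusztig sheaves for affine quivers and $g$-loops quivers}, arXiv:2006.12780.
\bibitem[H2]{H2} L. Hennecart, \emph{Geometric realisations of the unipotent enveloping algebra of a quiver}, arXiv:2209.06552.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Q. J. Math. 45 (1994).
\bibitem[La]{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).
\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras II}, Progr. Theoret. Phys. Suppl. 102 (1990).
\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. 4 (1991).
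\bibitem[MN]{MN} K. McGerty, T. Nevins, \emph{Morse decomposition for $D$-module categories on stacks}, arXiv:1402.7365.
\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \emph{Characteristic varieties of character sheaves}, Invent. Math. 93 (1988).
\bibitem[Ri]{Ri} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[Sa]{Sa} T. Saito, \emph{Characteristic cycle of the external product of constructible sheaves}, Manuscripta Math. 154 (2017).
\bibitem[We]{We} B. Webster, \emph{On generalized category $\mathcal O$ for a quiver variety}, Math. Ann. 368 (2017).
\bibitem[Zh]{Zh} T. Zhou, \emph{The Fourier transform and characteristic cycles of monodromic $\ell$-adic sheaves}, arXiv:2404.01621.
\end{thebibliography}

\end{document}
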